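# Parallel transport on open $p$-adic curves and over their function fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Xu proved that a vector bundle with strongly semistable reduction of degree zero on a proper $p$-adic curve is associated with a representation of the fundamental group. We replace the hypothesis on the reduction by semistability, allow arbitrary Higgs fields, and drop properness. Our main theorem identifies the continuous $\mathbb C_p$-representations of the geometric absolute Galois group of the function field, possibly ramified at infinitely many points, with the semistable generalized representations of degree zero. We deduce $p$-adic analogues of the theorems of Mehta–Seshadri and Simpson for open curves.

## 1. Introduction

**1.1.** On a compact Riemann surface, stable bundles of degree zero correspond to irreducible unitary representations of the fundamental group [NS65]. Mehta and Seshadri [MS80] extended this to punctured surfaces by means of parabolic bundles. Simpson [Si90] then treated arbitrary representations by means of parabolic Higgs bundles. We prove $p$-adic analogues of the last two results, and a statement in which the set of punctures may be infinite.

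**1.2.** Let $K$ be a complete discretely valued field of characteristic $0$ with residue field $k=\overline{\mathbb F}_p$. Let $\mathfrak C$ be the completion of $\overline K$ and $\mathfrak o$ its valuation ring.

Deninger and Werner [DW05] attached a representation to every bundle with strongly semistable reduction of degree zero on a proper $\overline K$-curve. The main theorem of Xu [Xu17] says that such a bundle is *Weil–Tate*: the bundle and the representation define the same generalized representation in the sense of Faltings [Fa05]. Higher-dimensional versions are in [DW20, Wü23].

On a proper curve, generalized representations are equivalent to Higgs bundles [Fa05, He25]. Faltings asked whether all semistable ones of degree zero come from representations. Xu [Xu22] described those that do by a condition of potentially strongly semistable reduction, and Heuer and Xu [HX24] showed that they form an open locus. Xu and Zhu [XZ26] treated nonzero nilpotent Higgs fields in rank two, for a suitable lifting of the curve. An obstruction was proposed in the preprint [An24], which we have not been able to consult; the later article [XZ26] records the question as open, even for zero Higgs field.

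**1.3.** Let $F$ be a function field of one variable over $\overline K$, and put $G=\operatorname{Gal}(\overline F/F)$. The limit of all finite covers of the corresponding curve is a perfectoid space $\mathfrak X$. A *generalized representation* of $G$ is a $G$-equivariant vector bundle on $\mathfrak X$ (2.2). It has a rational degree, so one can speak of semistability. There is a line bundle $\mathcal O(\lambda)$ of every degree $\lambda\in\mathbb Q$. Our main result is the following.

**Theorem 1.4** (cf. 5.2, 5.3).

(i) *The functor $W\mapsto W\otimes\mathcal O$ is an equivalence from continuous finite-dimensional $\mathfrak C$-representations of $G$ to semistable generalized representations of degree zero.*

(ii) *The bundle on $\mathfrak X$ underlying any generalized representation is a direct sum of line bundles $\mathcal O(\lambda_i)$.*

There is no condition on $p$, the rank, the reduction or the ramification. Infinitely ramified representations do occur: if $x\in F$ is nonconstant and $c_n:G\to\mathbb Z_p$ is the Kummer character of $x-n$, then $\exp(\sum_{n\ge2}p^nc_n)$ is one.

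**Theorem 1.5** (cf. 6.2, 6.4, 6.5). *Let $X$ be a smooth projective connected $\overline K$-curve, $D$ a finite set of closed points, and $U=X-D$.*

(i) *Continuous $\mathfrak C$-representations of $\pi_1(U)$ are equivalent to semistable vector bundles of degree zero on the pro-Kummer-étale site of $(X_{\mathfrak C},D)$.*

(ii) *A parabolic bundle with rational weights on $(X_{\mathfrak C},D)$ is associated with a representation of $\pi_1(U)$ if and only if it is semistable of degree zero.*

(iii) *If $U$ is hyperbolic, these representations are equivalent to semistable parabolic Higgs bundles of degree zero, with rational weights and arbitrary residues.*

Deninger–Werner bundles are semistable of degree zero [DW05, Thm. 13]. So the case $D=\emptyset$ of (ii) contains Xu's theorem, read on the pro-étale site. The case $D=\emptyset$ of (i) answers Faltings' question for curves over $\overline K$ (6.6).

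As in [Xu17], curves are defined over $\overline K$ and bundles over $\mathfrak C$. The equivalence in (iii) depends on choices, and we do not claim that it respects tensor products.

**1.6.** The proof has two parts. The first is a triviality criterion for bundles on $\mathfrak X$ that involves no group action (4.1). We approximate the iterated Frobenius pullbacks of a bundle by a bounded family on one fixed curve over a finite ring, and obtain periodicity. This use of finiteness goes back to Lange–Stuhler [LS77] and [DW05]. The construction is modelled on the Higgs–de Rham flow of Lan–Sheng–Zuo [LSZ19], and the estimates come from the method of Tate [Ta67] and Sen and from the field of norms [Wi83].

The second part shows that a stable object satisfies the criterion. Following the strategy of Uhlenbeck and Yau [UY86], we extract a destabilizing subobject from a degenerating sequence.

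Section 2 contains preliminaries, and Section 3 the local estimate. The two parts of the proof occupy Sections 4 and 5. Open curves are treated in Section 6.

## 2. Notation and preliminaries

**2.1.** We normalize $v(p)=1$ and fix compatible rational powers of $p$. The letters $a,b,\delta,\eta$ denote positive rational numbers. The valuation of a vector or a matrix is the least valuation of its entries.

Fix $x\in F-\overline K$. A *curve* is a smooth projective $\overline K$-curve $X$ whose function field is a finite extension of $F$ in $\overline F$. We write $G_X\subset G$ for its absolute Galois group and $\deg_X x$ for the degree of $x:X\to\mathbb P^1$.

A *model* is a projective semistable $\mathcal O_{\overline K}$-model $\mathcal X$ of a curve, on which $x$ extends to a morphism to $\mathbb P^1$. Its *vertices* are the generic points of $\mathcal X_k$. Every model is defined over a finite extension of $K$. By semistable reduction, models are cofinal among all projective flat models. Put
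$$(\mathfrak X,\mathcal O)=\varprojlim(\mathcal X_k,\mathcal O_{\mathcal X}),\qquad \mathcal O_a=\mathcal O/p^a .$$
The points of $\mathfrak X$ are the valuation rings of $\overline F$ dominating $\mathcal O_{\overline K}$, and these rings are the stalks of $\mathcal O$. An index $a$ will denote reduction modulo $p^a$. For $a\le1$, the Frobenius $\varphi$ of $\mathcal O_a$ induces an isomorphism $\mathcal O_{a/p}\simeq\mathcal O_a$.

**2.2.** A *lattice* is a compatible system $\mathcal V=(\mathcal V_a)$ of finite locally free $\mathcal O_a$-modules. A *vector bundle* on $\mathfrak X$ is a lattice up to isogeny. Since the stalks are valuation rings, the inverse image of a finite type submodule of $\mathcal V_a$ is a lattice isogenous to $\mathcal V$.

A finite locally free $\mathcal O_a$-module descends to some $\mathcal X_a$. It then lifts to a bundle on $\mathcal X$, because there are no obstructions on a curve. In particular it is the reduction of a lattice.

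The *degree* of a lattice is its total degree on such a special fibre, divided by $\deg_Xx$. Vertical divisors have total degree zero, so the degree is invariant under isogeny. Let $\mathcal O(\lambda)$ be the fractional ideal generated by $1$ where $x$ is integral and by $x^\lambda$ where $x^{-1}$ is integral. It has degree $\lambda$, and for $\lambda\geq0$ it is generated by the sections $1$ and $x^\lambda$.

A *$G$-lattice* is a lattice with a semilinear action of $G$ such that sections of each $\mathcal V_a$ over quasi-compact opens have open stabilizers. For each $a$ there is then a bundle $\mathcal E$ on a model of some curve $X$, with a $G_X$-equivariant isomorphism $\mathcal E_a\simeq\mathcal V_a$ on $\mathfrak X$.

A *generalized representation* is a $G$-lattice up to isogeny. A *subobject* is a compatible system of $G$-stable locally direct summands $\mathcal S_a\subset\mathcal V_a$. By saturation, this notion does not depend on the lattice. Stability and semistability are defined as usual.

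**Lemma 2.3.**

(i) (Maximum principle.) *Let $U\subset\mathcal X_k$ be open. A section of $\mathcal O_a$ above $U$ that vanishes above the vertices of $U$ is zero.*

(ii) *We have $H^0(\mathfrak X,\mathcal O_a)=\mathfrak o/p^a$. Moreover $H^0(\mathfrak X,\mathcal O(\lambda)_a)=0$ for $\lambda<0$, and $H^1(\mathfrak X,\mathcal O(\lambda)_a)=0$ for $\lambda\ge0$.*

(iii) *If one $\mathcal V_a$ is trivial, then $\mathcal V$ is trivial.*

(iv) *A lattice of rank one and degree $\lambda$ is isogenous to $\mathcal O(\lambda)$.*

*Proof.* (i) Suppose the section is nonzero. Descend it to a model $\mathcal Y\to\mathcal X$ and divide by the largest possible power of $p$. We get a nonzero function on the reduced curve $\mathcal Y_k|_U$ that vanishes on the noncontracted components. It is constant on each connected component of a fibre. Each of these meets a noncontracted component, since $\mathcal Y_k$ is connected. This is a contradiction.

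(ii) The first formula holds on each model. The second follows from it by multiplying a section by $1$ and by $x^{-\lambda}$.

For the third, we use a standard argument with Jacobians (compare [DW05]). Let $Y\to X$ be the maximal abelian étale cover of exponent $n$. The pullback $J_X\to J_Y$ kills $J_X[n]$, so it is divisible by $n$. By the Néron property, so is the map of semiabelian schemes $\operatorname{Pic}^0_{\mathcal X}\to\operatorname{Pic}^0_{\mathcal Y}$. Passing to Lie algebras and to the limit gives $H^1(\mathfrak X,\mathcal O_a)=0$. For $\lambda>0$, use the surjection $\mathcal O^2\to\mathcal O(\lambda)$ and the vanishing of $H^2$.

(iii) By (ii), a basis lifts successively.

(iv) We may assume $\lambda=0$. A vertical $\mathbb Q$-divisor on a regular model defines a lattice isogenous to $\mathcal O$. By Zariski's lemma, a twist by such a lattice has degree zero on every component. Its class in $\operatorname{Pic}^0(\mathcal X_k)$ is torsion because $k=\overline{\mathbb F}_p$, so it dies on one of the covers used in (ii). Now apply (iii). ∎

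**2.4.** We call $\mathcal V$ *$\delta$-trivial* if there is a trivial lattice between $p^\delta\mathcal V$ and $\mathcal V$. For $a>\delta$, this is equivalent to the existence of a map $\mathcal O_a^r\to\mathcal V_a$ whose cokernel is killed by $p^\delta$, where $r$ is the rank. Indeed, the image of such a map defines a lattice that is trivial modulo $p^{a-\delta}$, and 2.3(iii) applies. *The property therefore depends only on $\mathcal V_a$, for any $a>\delta$.*

It passes to direct summands, because the endomorphisms of a trivial bundle are constant matrices.

**Lemma 2.5.** *Let $\mathcal V\neq0$ have degree zero. For every $\eta$ and every $a\geq1$, there is a section of $\mathcal V(\eta)_a$ that is nonzero modulo $p$.*

*Proof.* We may assume that $\mathcal V$ comes from a bundle on a model. Let $E$ be the maximal destabilizing subbundle of its generic fibre, of rank $n$ and slope $\mu\ge0$. On the bundle of lines in $E$, let $h$ be the class of $\mathcal O(1)$ and $f$ the class of a fibre. The class $h+(\mu+\epsilon)f$ is ample for $\epsilon>0$ [Mi87, Thm. 3.1].

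Intersect $n-1$ general divisors in a large multiple of this class. We obtain a finite cover on which the tautological line has degree $\mu-(n-1)\epsilon$ times the degree of the cover. For small $\epsilon$, 2.3(iv) gives a nonzero map $\mathcal O(-\eta)\to\mathcal V$. Divide it by the largest possible integral power of $p$. ∎

**2.6.** We use the structure of Berkovich curves and the slope formula [BPR13, Th05]. There is a continuous closed surjection $\mathfrak X\to X^{\rm an}:=X^{\rm an}_{\mathfrak C}$. Let $\mathbb H(X)$ be the set of points not of type 1, with its path metric. The rank one points of $\mathfrak X$ above a point of $\mathbb H(X)$ form one $G_X$-orbit.

A section $s$ of $\mathcal V_a$ has a valuation $v(s):\mathfrak X\to[0,a]$, which comes from a piecewise affine function on some curve. For a piecewise affine function $u$, let $\Delta u(z)$ be the sum of its outgoing slopes at $z$. Then $\sum_z\Delta u(z)=0$. Pullback by a finite map multiplies $\Delta u$ by the local degree, which at a point of type 2 is the residue degree.

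Let $z$ be of type 2, with residue curve $C_z$, and let $y$ be a rank one point above it. Let $\mathcal E$ be a bundle on a model $\mathcal X$ of $X$. A subspace $\ell\subset\mathcal E\otimes\kappa(y)$ generates a subbundle of the pullback of $\mathcal E$ to a finite cover of $C_z$. We write $\deg_z\ell$ for its degree divided by the degree of the cover.

These numbers are bounded above in terms of $\mathcal E|_{\mathcal X_k}$. If $z$ is not a vertex, the pullback is trivial. In that case $\deg_z\ell\le0$, with equality exactly when $\ell$ is defined over $k$. For a $G_X$-stable locally direct summand $\mathcal S$ of $\mathcal E_a$ on $\mathfrak X$, we have
$$\sum_z\deg_z\mathcal S=\deg_Xx\cdot\deg\mathcal S.\tag{2.6.1}$$

**Lemma 2.7.** *Let $\mathcal V_a$ be $G_X$-equivariant and agree with $\mathcal E$ modulo a positive power of $p$. Let $\lambda\geq0$, let $\Sigma$ be a nonempty $G_X$-stable set of sections of $\mathcal V(\lambda)_a$, and put $u=\inf_{s\in\Sigma}v(s)$, a function on $X^{\rm an}$.*

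(i) *Suppose that $\Sigma$ is finite and that $u(z)<a$ at a point $z$ of type 2. Let $\ell$ be spanned by the leading term of a section attaining $u(z)$ at $y$. Then $\Delta u(z)\le\deg_z\ell+\lambda\deg_z\mathcal O(1)$.*

(ii) *The function $u$ is Lipschitz on $\mathbb H(X)$ with constant $M+\lambda\deg_Xx$, where $M$ depends only on $\mathcal E|_{\mathcal X_k}$. If $\mathcal E$ is a line bundle of degree zero on every component, one can take $M=0$.*

*Proof.* (i) The slopes of $v(s)$ at $y$ are the orders of vanishing of its leading term. Their sum is the degree of the line subbundle it spans. Moreover $u\le v(s)$, with equality at $y$.

(ii) We may assume that $\Sigma$ is finite. Where $u=a$ we have $\Delta u\le0$. So by (i), $\Delta u\le 0$ away from the vertices, and the positive part of $\Delta u$ has mass at most $M+\lambda\deg_Xx$. For general $t$, the absolute slopes of $u$ along the level set $u=t$ add up to $\sum_{u(z)<t}\Delta u(z)$. This bounds every slope. ∎

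**2.8.** We recall Ax's lemma [Ax70]. Let $H$ be a henselian rank one valued field of characteristic $(0,p)$, and let $h\in\overline H$. If $v(\sigma h-h)\ge t$ for all $\sigma\in\operatorname{Gal}(\overline H/H)$, then $v(h-h')\ge t-2$ for some $h'\in H$.

Let $y$ be a rank one point above $z\in\mathbb H(X)$. Suppose that a direct summand of $\mathcal E_{a+2,y}$ is invariant under the stabilizer of $y$ in $G_X$. Writing it as a graph and applying Ax's lemma, we see that it is congruent modulo $p^a$ to a subbundle of the generic fibre of $\mathcal E$. In particular, if $z$ has type 2, its local degree $\deg_z$ is an integer.

## 3. Galois-invariant norms in a toric tower

**3.1.** Let $K_n$ be the layer of degree $p^n$ in $K(\mu_{p^\infty})/K$, where we assume $\mu_{p^2}\subset K$. The valuation $\mathfrak d_j$ of the different of $K_{j+1}/K_j$ is at most $1$ and tends to $1$ [Ta67, §3.1]. Going up the tower, we assume that $\mathfrak d_j\ge1/2$ for all $j$.

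Since $k$ is algebraically closed, there are norm-compatible uniformizers $\varpi_n\in K_n$. If $j<n$ and $\sigma$ generates $\operatorname{Gal}(K_n/K_j)$, transitivity of the different gives
$$\mathfrak d_j=(p-1)p^{n-j-1}v(\sigma\varpi_n-\varpi_n).$$
As $v(\varpi_0)\le1/(p(p-1))$, it follows that
$$\tfrac12p^{j-n}\le v(\sigma\varpi_n/\varpi_n-1)\le2p^{j-n}.\tag{3.1.1}$$
In particular $\varpi_{n+1}^p/\varpi_n\equiv1\pmod{p^b}$, where from now on $b=1/(2p)$.

**3.2.** A *chart* is an affine open $\operatorname{Spec}R$ of a regular model over $\mathcal O_K$ that meets the special fibre and is étale over $\mathcal O_K[\xi,\xi']/(\xi\xi'-\varpi_0)$. Choose compatible roots $\xi_n=\xi^{1/p^n}$, and put
$$\xi'_n=\varpi_n/\xi_n,\qquad R_n=R\otimes_{\mathcal O_K[\xi,\xi']}\mathcal O_{K_n}[\xi_n,\xi_n'].$$
This ring is regular of dimension two and finite over $R$.

Let $w\in\mathfrak X$ lie above a vertex of the chart, and let $H\subset\overline F$ be the henselization of $\operatorname{Frac}R$ at $w$. Put $H_n=HK_n(\xi_n)$ and $\Gamma_n=\operatorname{Gal}(\overline F/H_n)$, also for $n=\infty$.

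One of $\xi,\xi'$ is a unit at $w$, and its residue is a $p$-basis. Hence $H_n/H$ has ramification index $p^n$ and inseparable residue degree $p^n$. It follows that $R_n$ embeds in $\overline F$. By 3.1,
$$\varphi(R_{n+1})\text{ lies in the image of }R_n\text{ in }\mathcal O_b.\tag{3.2.1}$$

For the valuation filtration we have $\operatorname{gr}H_{n-1}=(\operatorname{gr}H_n)^p$. The monomials $\xi_n^i\xi_n'^{\,i'}$ with $0\le i,i'<p^{n-j}$ form an orthogonal basis of $H_n$ over $H_j$. Together with (3.1.1), this gives
$$v(\sigma h-h)\ge v(h)+\tfrac12p^{j-n}\qquad(\sigma\in\Gamma_j,\ h\in H_n).\tag{3.2.2}$$

The completion of $H_\infty$ is perfectoid. By almost purity [Sc12], its finite extensions contain elements of trace $1$ and valuation arbitrarily close to $0$. So over $H_\infty$, Ax's lemma holds with an arbitrarily small loss in place of $2$.

Write $v(h;H_n)=\sup_{h'\in H_n}v(h-h')$. For $h\in H_\infty$, the orthogonal bases show that this supremum is attained.

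**Lemma 3.3.** *Let $n\ge j$ and $h\in H_\infty$. If $v(\sigma h-h;H_n)\ge t$ for all $\sigma\in\Gamma_j$, then $v(h;H_n)\ge t-2p^{j-n}$.*

*Proof.* Suppose $h\in H_l$ with $l>n$. Write $h=h'+g$, where $h'$ is the constant term of $h$ in the monomial basis over $H_{l-1}$. We claim that $v(g)\ge t-2p^{j-l}$.

Choose two elements of $\Gamma_j$ as follows.

- $\sigma_1$ fixes $K_l$ and multiplies $\xi_l$ by a primitive $p^{l-j}$-th root of unity $1+c_1$.
- $\sigma_2$ fixes $\xi_l$ and generates $\operatorname{Gal}(K_l/K_j)$. Put $1+c_2=\sigma_2\varpi_l/\varpi_l$.

Both $c_1$ and $c_2$ have valuation in $(0,2p^{j-l}]$. By the orthogonal basis over $H$, the operators $(\sigma_1-1)/c_1$ and $(\sigma_2-1)/c_2$ do not decrease valuations on $H_l$. They induce derivations of $\operatorname{gr}H_l$, which kill the $p$-th powers $\operatorname{gr}H_{l-1}$. These derivations multiply $\xi_l^i\xi_l'^{\,i'}$ by $i-i'$ and by $i'$ respectively.

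If $g\ne0$, one of the two derivations therefore sends the leading form of $g$ to a nonzero element without constant term. For the corresponding pair $(\sigma,c)$ we get
$$t\le v(\sigma g-g;H_{l-1})=v(g)+v(c),$$
which proves the claim.

Now $h'$ satisfies the hypothesis with $t$ replaced by $t-2p^{j-l}$. Descend to level $n$, and use $\sum_{l>n}2p^{j-l}\le2p^{j-n}$. ∎

We write norms additively. For a basis $\mathbf e$, let $\nu_{\mathbf e}$ be the least valuation of the coordinates.

**Proposition 3.4.** *There is a constant $C_r$, depending only on $p$ and $r$, with the following property. Let $E$ be an $H$-vector space of dimension $r$. Let $\nu$ be a $\Gamma_0$-invariant norm on $E\otimes_H\overline F$, at bounded distance from the norm of a basis. Then for every $n\ge0$ there is a basis $\mathbf e$ of $E\otimes_HH_n$ with $|\nu-\nu_{\mathbf e}|\le C_rp^{-n}$.*

*Proof.* We argue by induction on $r$. Implied constants depend only on $p$ and $r$. Let $E'\subset E$ be a hyperplane, let $\mathbf e_n$ be the bases given by induction for $E'$, and put $\nu_n=\nu_{\mathbf e_n}$.

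Write $\mathbf e_n=\mathbf e_{n-1}g_n$. Then $v(g_n^{\pm1})\ge-C'p^{-n}$, with $C'=(p+1)C_{r-1}$. Fix $j$ with $p^j\ge8C'$. For $\sigma\in\Gamma_j$ write $\sigma\mathbf e_n=\mathbf e_nA_n$. We have $A_0=1$ and
$$A_n-1=g_n^{-1}(A_{n-1}-1)\sigma(g_n)+g_n^{-1}(\sigma g_n-g_n).$$
By (3.2.2) and induction on $n$,
$$v(A_n-1)\ge\tfrac14p^{j-n}.\tag{3.4.1}$$

Choose $e\in E-E'$, and put $t=\sup\{\nu(e-f):f\in E'\otimes\overline F\}$, which is finite. It suffices to find, for every $l$, a vector $f\in E'\otimes H_l$ with $\nu(e-f)\ge t-O(p^{-l})$. Indeed, $\mathbf e_l$ and a suitable $K_l$-multiple of $e-f$ then form the required basis.

For any $n$, choose $f\in E'\otimes\overline F$ with $\nu(e-f)\ge t-p^{-n}$. By invariance,
$$\nu_n(\sigma f-f)\ge t-O(p^{-n})\qquad(\sigma\in\Gamma_0).$$
For $n=0$, Ax's lemma now settles all the cases $l<j+4$.

Otherwise take $n=l-j-4$. By Ax's lemma over $H_\infty$, we may assume that $f\in E'\otimes H_\infty$, at the cost of a further $O(p^{-n})$. Let $f'\in E'\otimes H_l$ approximate each coordinate of $f$ optimally, and put $d=\nu_n(f-f')$. By (3.4.1), each coordinate $h$ of $f-f'$ satisfies
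$$v(\sigma h-h;H_l)\ge\min\bigl(t-O(p^{-n}),\ d+\tfrac14p^{j-n}\bigr)\qquad(\sigma\in\Gamma_j).$$
By Lemma 3.3, $d$ is at least this minimum less $2p^{j-l}$. Since $2p^{j-l}<\frac14p^{j-n}$, we get $d\ge t-O(p^{-n})=t-O(p^{-l})$. So $f'$ is the required vector. ∎

## 4. A triviality criterion

**Theorem 4.1.** *Let $\mathcal V$ be a lattice of rank $r$ and degree zero. The following conditions are equivalent.*

(a) *$\mathcal V$ is isogenous to $\mathcal O^r$.*

(b) *There is a constant $c$ such that, for all $\eta$ and all $a>c$, there are sections $s_1,\dots,s_r$ of $\mathcal V(\eta)_a$ with $s_1\wedge\dots\wedge s_r\not\equiv0\pmod{p^c}$.*

That (a) implies (b) is clear. The converse is proved in 4.4–4.7, after two preliminary results. The first is a variant, with bounded denominators, of the usual passage from Frobenius modules to $\mathbb F_p$-local systems, due to Katz and Fontaine.

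**Lemma 4.2.** *Let $3\delta<a\le1$, and let $\mathcal G$ be a locally free $\mathcal O_a$-module of rank $r$. If there is a map $g:\mathcal G\to\varphi^*\mathcal G$ whose cokernel is killed by $p^\delta$, then $\mathcal G$ is $\delta$-trivial.*

*Proof.* Let $\mathbb L$ be the image in $\mathcal G_{a-2\delta}$ of the sheaf of solutions of $\varphi^*e=g(e)$.

At a point $y$, the ring $\mathcal O_{a,y}$ is a quotient of the tilt of $\mathcal O_y$. This tilt is a valuation ring of characteristic $p$ with algebraically closed fraction field. Lift $g$ to a matrix $B$ over it, so that $v(B^{-1})\ge-\delta$. By Lang's theorem, there is an invertible matrix $P$ over the fraction field with $\varphi(P)=BP$. This equation gives
$$v(P)\ge0,\qquad v(P^{-1})\ge-\delta/(p-1).$$

If $Pz$ is a solution modulo $p^a$, then $v(\varphi(z)-z)\ge a-2\delta$. So $z$ is congruent to a vector of $\mathbb F_p^r$ to that precision. Hence $\mathbb L_y=P\,\mathbb F_p^r$ has dimension $r$, and it generates a submodule containing $p^\delta\mathcal G_{a-2\delta,y}$.

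A basis of $\mathbb L_y$ retains this generating property near $y$, and therefore remains independent. Thus $\mathbb L$ is locally constant. It comes from a finite étale cover of some $\mathcal X_k$, which lifts to $\mathcal X$ and splits on $\mathfrak X$. So $\mathbb L$ is constant, and 2.4 applies. ∎

**Proposition 4.3.** *Let $\mathcal Y$ be a regular model over $\mathcal O_{K'}$, where $K'/K$ is finite. Let $a,\delta\in v(K'^\times)$ satisfy $3\delta<a\le1$, and let $\mathcal G^0$ be a bundle of rank $r$ and degree zero on $\mathcal Y_a$. Suppose that for every $J$ there are bundles $\mathcal G^1,\dots,\mathcal G^J$ of rank $r$ on $\mathcal Y_a$ such that:*

(i) *for $n<J$, there is a map $f_n:\varphi^*\mathcal G^n\to\mathcal G^{n+1}$ whose cokernel is killed by $p^\delta$;*

(ii) *for $n\le J$, we have $H^0(\mathcal Y_k,\mathcal G^n(-2)|_{\mathcal Y_k})=0$.*

*Then $\mathcal G^0$ is $\delta$-trivial on $\mathfrak X$.*

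*Proof.* Write $\mathcal O_{K'}/p^a=k[\pi]/\pi^\mu$ and $\delta=v(\pi^h)$. The curve $\mathcal Y_a$ and the bundles $\mathcal O(1)$ and $\mathcal G^0$ descend to $\mathbb F_q[\pi]/\pi^\mu$ for some $q$.

Lift the curve and $\mathcal G^0$ to a flat projective curve $\mathcal Z$ over $\mathbb F_q[[\pi]]$ and a bundle $\mathcal H^0$ on it. Since $\mu\ge2$, both $\mathcal Z$ and $\mathcal Z'=\mathcal Z\otimes k[[\pi]]$ are regular. Their absolute Frobenius morphisms are therefore flat.

*Finiteness.* Consider the bundles on $\mathcal Z\bmod\pi^\mu$ that have rank $r$, have degree zero and satisfy (ii). We show that there are finitely many up to isomorphism. Map the special fibre finitely to $\mathbb P^1$ by a sufficiently ample line bundle. The direct images of their reductions have fixed rank and Euler characteristic, and have no sections after a twist by $-1$. So there are finitely many direct images, each with finitely many module structures. Each infinitesimal lifting step then has finitely many solutions.

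Let $J$ be the number of these bundles, and take a chain of length $J$.

*Lifting the chain.* We construct bundles $\mathcal H^n$ on $\mathcal Z'$, isomorphic to $\mathcal G^n$ modulo $\pi^{\mu-h}$, such that
$$\varphi^*\mathcal H^n\subset\mathcal H^{n+1}\subset\pi^{-h}\varphi^*\mathcal H^n.\tag{4.3.1}$$
Suppose $\mathcal H^n$ is given. As $p(\mu-h)\ge\mu$, we have $\varphi^*\mathcal H^n/\pi^\mu\simeq\varphi^*\mathcal G^n$. Put
$$\mathcal H^{n+1}=\pi^{-h}\ker(\varphi^*\mathcal H^n\to\mathcal G^{n+1}/\pi^h).$$
Locally, $f_n$ lifts to a matrix whose cokernel is killed by $\pi^h$. This shows that $\mathcal H^{n+1}$ is locally free and that $f_n$ identifies it with $\mathcal G^{n+1}$ modulo $\pi^{\mu-h}$.

*Descent to $\mathbb F_q$.* Inside $\varphi^{n*}\mathcal H^0[1/\pi]$, the sheaf $\mathcal H^n$ has finitely many conjugates under $\operatorname{Gal}(k/\mathbb F_q)$. Replace it by their intersection. This is reflexive, hence locally free, and it descends to $\mathcal Z$. The inclusions (4.3.1) persist because $\varphi$ is flat. Condition (ii) persists because the reduction of the intersection injects into the direct sum of the reductions.

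*Conclusion.* By the choice of $J$, there are $l<n$ with $\mathcal H^l\simeq\mathcal H^n$ modulo $\pi^\mu$. Pull the reductions back to $\mathfrak X$, and apply Lemma 4.2 to $\bigoplus_{l\le i<n}\mathcal H^i/\pi^\mu$. It follows that $\mathcal H^l/\pi^\mu$ is $\delta$-trivial.

If $\mathcal H^{i+1}/\pi^\mu$ is $\delta$-trivial, then $\varphi^*\mathcal H^i/\pi^\mu$ is $2\delta$-trivial by (4.3.1). Since $\mathcal O_{a/p}\simeq\mathcal O_a$, the bundle $\mathcal H^i/\pi^\mu$ is then $(2\delta/p)$-trivial, and so $\delta$-trivial. Descending induction finishes the proof. ∎

**4.4.** Assume 4.1(b). The lattice $(\det\mathcal V)^{-1}$ is isogenous to $\mathcal O$. Adding it as a summand and increasing $c$, we may assume that $\det\mathcal V\simeq\mathcal O$ and that $c$ is an integer.

Enlarge $K$, ending with a field as in 3.1, and resolve the nodes. We obtain a regular model $\mathcal X$ over $\mathcal O_K$ whose special fibre is covered by finitely many charts $U_i=\operatorname{Spec}R_i$, and a bundle $\mathcal E$ on it with $\mathcal E_{c+3}\simeq\mathcal V^\vee_{c+3}$. Let $E$ be its generic fibre. By 2.4, it suffices to show that $\mathcal E$ is $\delta$-trivial for some $\delta<c+3$.

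Choose an integer $C\ge2C_r+1$, and then $m$ such that
$$\epsilon:=Cp^{-m}<\frac b{12p(r+3)}.$$
Let $\theta_n$ be the power of $\varpi_{m+n}$ that has valuation $\epsilon p^{-n}$. Put $\theta=\theta_0$ and $\vartheta=\theta^{r+2}$. Then $\varphi^n(\theta_n)=\theta$ in $\mathcal O_b$.

Choose a regular model $\mathcal Y\to\mathcal X$ over some $\mathcal O_{K'}\ni p^{b/4}$, whose function field contains all the rings $R_{i,m}$. *These choices are now fixed.*

Put $\Sigma_\eta=\operatorname{Hom}_{\mathfrak X}(\mathcal E_{c+3},\mathcal O(\eta)_{c+3})$. This set is stable under the arithmetic Galois group $\operatorname{Gal}(\overline F/K(\mathcal X))$. Its elements can be evaluated on $p^{-c-2}\mathcal E$, with values defined modulo $p$. Put
$$u=\inf_{s_1,\dots,s_r\in\Sigma_\eta}v(s_1\wedge\dots\wedge s_r).$$
By (b) and the maximum principle, $u<c$ at some vertex of $\mathcal X$. By 2.7, $u$ is Lipschitz with constant $r\eta\deg_Xx$.

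Given $J$, take $\eta$ so small that $p^J\eta\le1$ and that $u$ varies by at most $\epsilon p^{-J}$ on the images of the vertices of $\mathcal Y$. In what follows, $n\le J$.

**4.5.** Let $w\in\mathfrak X$ lie above a vertex of $\mathcal X$. For primitive $e\in\mathcal E_w$, put $\nu_w(e)=\inf_{s\in\Sigma_\eta}v_w(s(e))$. By Cramer's rule this lies in $[0,c+1]$. It extends to a norm on $E\otimes\overline F$, and these norms are Galois-equivariant. Define
$$\Lambda_i^n=\{e\in E\otimes R_{i,m+n}[1/p]\ :\ \nu_w(e)\ge0\text{ for all such $w$ above }U_i\}.$$
This is a finite reflexive module over the regular two-dimensional ring $R_{i,m+n}$, so it is projective. By Proposition 3.4, the norm $\nu_\Lambda$ that it defines at $w$ satisfies
$$\nu_w-\epsilon p^{-n}\le\nu_\Lambda\le\nu_w.\tag{4.5.1}$$
We also regard $\Lambda_i^n$ as an $\mathcal O$-module above $U_i$. The maximum principle gives, wherever the terms are defined,
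$$\theta_n\Lambda_i^n\subset\Lambda_j^n,\qquad\theta_n\Lambda_i^{n+1}\subset\Lambda_i^n\subset\Lambda_i^{n+1},\qquad s(\Lambda_i^n)\subset\mathcal O(\eta).\tag{4.5.2}$$

We claim that if $y$ lies above a vertex of $\mathcal Y$ and $e\in\Lambda^n_{i,y}$ is primitive, then
$$v_y(s(e))<(r+2)\epsilon p^{-n}\quad\text{for some }s\in\Sigma_\eta.\tag{4.5.3}$$
Let $g$ be the quotient of local generators of $\det\Lambda_i^n$ and $\det\mathcal E$. The infimum of the valuations of the determinants $s_1\wedge\dots\wedge s_r$ on $\Lambda_i^n$ is $u+v(g)$. By (4.5.1), this is at most $r\epsilon p^{-n}$ at the vertices of $U_i$. The maximum principle for $g^{-1}$ and the choice of $\eta$ then give $u+v(g)\le(r+1)\epsilon p^{-n}$ at $y$. The claim follows from Cramer's rule.

**4.6.** By (3.2.1), $\varphi^n$ maps $R_{i,m+n}$ into $\mathcal O_{\mathcal Y}/p^b$, which is a subsheaf of $\mathcal O_b$ by normality. We can therefore define a bundle on $\mathcal Y_b|_{U_i}$ by
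$$P_i^n=\Lambda_i^n\otimes_{\varphi^n}\mathcal O_{\mathcal Y}/p^b.$$
The inclusions (4.5.2) give the following maps.

- On $\mathcal Y_b$, there are maps $\iota_i:\varphi^*P_i^n\to P_i^{n+1}$ and $\iota_i'$ in the opposite direction, with both composites equal to $\theta^p$.
- On $\mathfrak X$, multiplication by $\theta_n$ induces maps $\tau^n_{ij}:P_i^n\to P_j^n$.
- On $\mathfrak X$, each $s\in\Sigma_\eta$ induces $s^{(n)}:P_i^n\to\mathcal O(p^n\eta)_b$.

They satisfy
$$s^{(n)}\tau^n_{ij}=\theta s^{(n)},\qquad s^{(n+1)}\iota_i=\varphi^*s^{(n)},\qquad\theta^{2p-1}\tau_{ij}^{n+1}=\iota_j\,\varphi^*(\tau^n_{ij})\,\iota'_i.$$

The essential point is that *every $\tau_{ij}^n$ is defined on the fixed model $\mathcal Y$ modulo $p^{b/2}$.* This is clear for $n=0$. If it holds for $n$, then $\varphi^*\tau_{ij}^n$ is defined on $\mathcal Y$ modulo $p^b$. The last identity gives the assertion for $n+1$, since $(2p-1)\epsilon\le b/2$.

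By (4.5.3), the following holds for $\gamma\in\mathcal O_{K'}$ with $v(\gamma\vartheta)\le b$, and for a local section $e$ of $P_i^n$:
$$\text{if $\gamma\vartheta$ divides $s^{(n)}(e)$ for all $s$, then $\gamma$ divides $e$.}\tag{4.6.1}$$
Indeed, divisibility can be checked at the vertices of $\mathcal Y$.

**4.7.** Let $\Pi^n$ be the product, over $s\in\Sigma_\eta$, of copies of the direct image of $\mathcal O(p^n\eta)_{b/4}$ on $\mathcal Y$. Let $Q_i^n\subset P_i^n$ consist of the sections $e$ such that $\vartheta$ divides every $s^{(n)}(e)$. Let $\mathcal G_i^n\subset\Pi^n$ be the image of the map
$$e\mapsto(s^{(n)}(e)/\vartheta)_s.$$
We verify the hypotheses of Proposition 4.3, with $a=b/4$ and $\delta=(r+p+2)\epsilon$.

*The $\mathcal G_i^n$ are locally free of rank $r$.* Locally lift $P_i^n$ to a free $\mathcal O_{\mathcal Y}$-module, and let $\widetilde Q$ be the inverse image of $Q_i^n$. By the maximum principle, $\widetilde Q$ is cut out by conditions at the vertices. So it is reflexive, and hence locally free. By (4.6.1), the kernel of $\widetilde Q\to\Pi^n$ is $p^{b/4}\widetilde Q$.

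*They glue to a sheaf $\mathcal G^n$.* Let $e\in Q_i^n$. By 4.6, $\tau_{ij}^n(e)$ is locally congruent modulo $p^{b/2}$ to a section of $P_j^n$ on $\mathcal Y$. By (4.6.1), this section has the form $\theta e'$. Then $e'\in Q_j^n$, and $e$ and $e'$ have the same image in $\Pi^n$.

*Condition* (i). Let $e\in Q_i^n$. By (4.6.1), $\iota_i(\varphi^*e)=\vartheta^{p-1}e'$ for some $e'\in Q_i^{n+1}$. The image of $e'$ is the coordinatewise $p$-th power of the image of $e$. So the $p$-th power map $\Pi^n\to\Pi^{n+1}$ induces a map $\varphi^*\mathcal G^n\to\mathcal G^{n+1}$. Its cokernel is killed by $\vartheta\theta^p$, because $\vartheta P_i^n\subset Q_i^n$ and $\theta^pP_i^{n+1}\subset\operatorname{im}\iota_i$.

*Condition* (ii). The special fibre of $\mathcal G^n$ is isomorphic to a subsheaf of $\mathcal G^n$, and so of $\Pi^n$. By 2.3(ii) and $p^n\eta\le1$, the sheaf $\Pi^n(-2)$ has no nonzero sections.

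*The initial term.* The bundle $\mathcal G^0$ is the reduction of the following bundle on $\mathcal Y$:
$$\mathcal G=\{e\in p^{-c-2}\mathcal E_{\mathcal Y}\ :\ s(e)\text{ is integral for all }s\in\Sigma_\eta\}.$$
It contains $\mathcal E_{\mathcal Y}$ and has degree zero. It increases as $\eta$ decreases, because $\mathcal O(\lambda)$ is globally generated for $\lambda\geq0$. Since $\mathcal Y$ is noetherian, it is independent of $\eta$ for small $\eta$. Thus a single $\mathcal G^0$ serves for every $J$.

By Proposition 4.3, $\mathcal G$ is $\delta$-trivial. Hence $\mathcal E$ is $(c+2+\delta)$-trivial, and $\delta<1$. This proves Theorem 4.1. ∎

## 5. Semistable generalized representations

**Proposition 5.1.** *A stable $G$-lattice $\mathcal V$ of degree zero satisfies 4.1(b).*

*Proof.* Choose a model $\mathcal X$ of a curve $X$ to which $\mathcal V_3$ descends equivariantly. Let $\Omega_\rho\subset\mathbb H(X)$ be the set of points at distance at most $\rho$ from its skeleton. This set is compact in $X^{\rm an}$.

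For integers $l\ge3$ and $1\le j\le r$, put
$$\Sigma_l=H^0(\mathfrak X,\mathcal V(1/l)_l),\qquad u_{j,l}=\inf_{s_1,\dots,s_j\in\Sigma_l}v(s_1\wedge\dots\wedge s_j).$$
These functions increase with $l$. By 2.7, they are Lipschitz with a constant independent of $l$. So for each $j$, the sequence is either bounded on every $\Omega_\rho$ or tends to infinity uniformly on every $\Omega_\rho$.

For $j=1$ it is bounded, by Lemma 2.5 and the maximum principle. Let $j$ be the largest index for which it is bounded. If $j=r$, then 4.1(b) holds. We assume $j<r$ and construct a subobject of rank $j$ and nonnegative degree, which contradicts stability.

*Step 1: construction above $\mathbb H(X)$.* Fix $\rho$ and $a$. Choose $B$ with $u_{j,l}<B$ on $\Omega_\rho$ for all $l$. Then choose $l$ with $u_{j+1,l}>a+2B$ on $\Omega_\rho$.

For $y\in\mathfrak X$ above $\Omega_\rho$, choose $s_1,\dots,s_j\in\Sigma_l$ whose wedge has valuation less than $B$ at $y$. Trivialize $\mathcal O(1/l)$ near $y$, lift these vectors to a free $\mathcal O_y$-module, and let $S$ be the saturation of their span. Then $p^BS$ lies in the span, and every element of $\Sigma_l$ lies in $S$ modulo $p^{a+B}$.

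It follows that the image $\mathcal S_{a,y}$ of $S$ in $\mathcal V_{a,y}$ does not depend on the choices, nor on $l$. These summands are compatible in $a$ and are $G$-equivariant. The same vectors work near $y$, so they form a locally direct summand above each $\Omega_\rho$.

*Step 2: the degree.* For $z$ of type 2, put $d(z)=\deg_z\mathcal S$. By 2.8 this is an integer, and $d(z)\le0$ away from the vertices.

Let $Z$ be a finite set of points of type 2 containing the vertices. For large $l$, choose a finite $G_X$-stable set of wedges as in Step 1, whose least valuation $u$ is less than $B$ on $Z$. By 2.7(i),
$$\Delta u(z)\le d(z)+(j/l)\deg_z\mathcal O(1)\qquad(z\in Z),$$
and $\Delta u\le0$ elsewhere. Summing and letting $l\to\infty$ gives $\sum_{z\in Z}d(z)\ge0$. By integrality, $d$ therefore has finite support, and
$$\sum_zd(z)\ge0.\tag{5.1.1}$$

*Step 3: constancy on small discs.* Fix $a$. Enlarge $X$ and $\mathcal X$ so that $d$ vanishes away from the vertices, and so that $\mathcal V_{a+4}$ comes equivariantly from a bundle $\mathcal E$ on $\mathcal X$.

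By 2.8, for each $z\in\mathbb H(X)$ there is an algebraic subbundle $S_z$ of the generic fibre of $\mathcal E$ that is congruent to $\mathcal S$ modulo $p^{a+2}$ at $z$. By continuity, for every large $\rho$, they are congruent modulo $p^{a+1}$ above a neighbourhood of $z$ in $\Omega_\rho$.

Let $\mathbb D$ be a component of the complement of the skeleton. It is an open disc, and we trivialize $\mathcal E$ near its specialization. At each point of $\mathbb D\cap\mathbb H(X)$, the reduction of $\mathcal S$ is a subspace defined over $k$. For type 2 this holds because $d=0$; for the other types the residue field is $k$.

This subspace is locally constant on each connected set $\mathbb D\cap\Omega_\rho$, so it is constant. Hence $\mathcal S_{a+4}$ is the graph of one invariant integral matrix above the whole of $\mathbb D\cap\mathbb H(X)$.

Let $f$ be an entry of this matrix, let $\gamma\in\mathcal O_{\overline K}$, and put $w=\min(v(f-\gamma),a+1)\ge0$. Locally on each $\Omega_\rho$, the entry $f$ is congruent modulo $p^{a+1}$ to a rational function. So $w$ has integer slopes, and $\Delta w=0$ wherever $w<a+1$.

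We claim that $w$ has no negative slope at a point $z\notin\Omega_{2a+2}$. Suppose it does. The function $w+\frac12\operatorname{dist}(z,\cdot)$ is lower semicontinuous on the compact ball of radius $2a+2$ about $z$. Its minimum there is less than $w(z)$. The minimum is therefore attained at a point $z'\ne z$, at distance less than $2a+2$ from $z$, with $w(z')<a+1$. By minimality, the slope of $w$ at $z'$ towards $z$ is positive. Since $\Delta w(z')=0$, another slope is at most $-1$. This contradicts minimality and proves the claim.

So $w$ is constant on $\mathbb D'\cap\mathbb H(X)$, for every component $\mathbb D'$ of $\mathbb D-\Omega_{2a+2}$. Choose $\gamma$ so as to maximize $w$ at one point of type 2 in $\mathbb D'$. If this maximum were less than $a+1$, the leading term of $f-\gamma$ would be nonconstant, and $w$ would have a nonzero slope. Therefore $w=a+1$, and $\mathcal S_a$ is constant above $\mathbb D'\cap\mathbb H(X)$.

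*Step 4: extension.* Extend $\mathcal S_a$ above the points of type 1 in each $\mathbb D'$ by this constant value. The result is a locally direct summand near those points.

Now let $z\in\mathbb H(X)$. By the Schwarz lemma, $S_z$ is also constant modulo $p^a$ on each component of $X^{\rm an}-\Omega_\rho$, for $\rho$ large. It agrees with $\mathcal S_a$ above a neighbourhood of $z$ in $\Omega_{\rho+1}$. Hence they agree above the inverse image of that neighbourhood under the retraction $X^{\rm an}\to\Omega_{\rho+1}$, which is a neighbourhood of $z$ in $X^{\rm an}$.

Thus $\mathcal S_a$ is a locally direct summand on all of $\mathfrak X$. By the maximum principle, such a summand is determined by its stalks above the points of type 2. So the $\mathcal S_a$ are compatible and $G$-stable. By (2.6.1) and (5.1.1), they define a subobject of nonnegative degree. ∎

**Theorem 5.2.** *The functor $W\mapsto W\otimes\mathcal O$ is an equivalence from continuous finite-dimensional $\mathfrak C$-representations of $G$ to semistable generalized representations of degree zero.*

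*Proof.* The functor is defined by choosing a $G$-stable free $\mathfrak o$-lattice in $W$. It is fully faithful by 2.3(ii). Its values are semistable, because subbundles of a trivial bundle have nonpositive degree.

A semistable object $V$ of degree zero is a successive extension of stable objects of degree zero. Their underlying bundles are trivial, by 5.1 and 4.1. An extension of trivial bundles is trivial, by 2.3(ii) and (iii). Hence $V=W\otimes\mathcal O$, where $W=H^0(\mathfrak X,V)$. The action of $G$ on $W$ is continuous because sections of $\mathcal V_a$ have open stabilizers. ∎

**Corollary 5.3.** *The bundle underlying any generalized representation is isomorphic to some $\bigoplus_i\mathcal O(\lambda_i)$.*

*Proof.* By 2.6 and 2.8, the degrees of subobjects are bounded above and have bounded denominators. Choose a subobject of maximal slope, and of maximal rank for that slope, and repeat on the quotient. This gives a filtration with semistable quotients of decreasing slopes. By Theorem 5.2, applied after a twist, a quotient of slope $\lambda$ is a sum of copies of $\mathcal O(\lambda)$. The filtration splits on $\mathfrak X$ by 2.3(ii). ∎

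## 6. Open curves and parabolic Higgs bundles

**6.1.** Let $X$ have function field $F$, and let $U=X-D$ be as in 1.5. Let $X_{\text{két}}$ and $X_{\text{prokét}}$ be the Kummer étale and pro-Kummer-étale sites of $(X_{\mathfrak C},D)$ [DLLZ23]. We compare bundles on the second site with the objects of 2.2.

The $p$-adic completion of the normalization in $\overline F$ of an affine open of a model is a perfectoid ring. So $\mathfrak X$ underlies a perfectoid space, whose integral structure sheaf is $\varprojlim\mathcal O_a$.

Locally on $X_{\mathfrak C}$, choose a logarithmic coordinate $T\in F$ that is not a proper power. Extracting all roots of $T$ gives an affinoid perfectoid cover. Vector bundles on $X_{\text{prokét}}$ are locally the $\widehat{\mathbb Z}(1)$-equivariant bundles on this cover [DLLZ23, §5.4].

As a v-sheaf, the cover is the quotient of the corresponding open of $\mathfrak X$ by $\operatorname{Gal}(\overline F/F(T^{1/\infty}))$. Indeed, the map is surjective and this group is transitive on its geometric fibres. So invariant functions and invariant maps to Grassmannians descend [Sc17, §8]. Consequently, pullback to $G$-equivariant bundles on $\mathfrak X$ is fully faithful and induces a bijection on subbundles.

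The pullback has a $G$-lattice. A finite type submodule of $\mathcal V_a$ on a quasi-compact open extends, by extension of coherent subsheaves on a model. So local lattices can be modified until they glue. We then take the sum of the finitely many $G$-conjugates.

We define degrees through this pullback, multiplied by $\deg_Xx$ so as to recover the usual normalization. The fibre of the pullback above a closed point $P\in X$ is a $\mathfrak C$-vector space with an action of the inertia group $\widehat{\mathbb Z}(1)$. We call this action the *local monodromy*. It is trivial for $P\in U$.

**Theorem 6.2.** *The functor $W\mapsto W\otimes\widehat{\mathcal O}$ is an equivalence from continuous $\mathfrak C$-representations of $\pi_1(U)$ to semistable vector bundles of degree zero on $X_{\text{prokét}}$. It preserves local monodromy.*

*Proof.* Full faithfulness and semistability follow from 5.2 and 6.1. Conversely, the pullback of a semistable bundle of degree zero has the form $W\otimes\mathcal O$, for a representation $W$ of $G$. Its fibres are identified with $W$. So the inertia groups at the points of $U$ act trivially on $W$, and $W$ factors through $\pi_1(U)$. The isomorphism descends by 6.1. ∎

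**6.3.** Vector bundles on $X_{\text{két}}$ are the bundles on root stacks along $D$, that is, the parabolic bundles with rational weights [Bo07]. Their degree is the parabolic degree. Put $\omega=\Omega^1_{X_{\mathfrak C}}(D)$. A *parabolic Higgs bundle* is such a bundle $E$ with a morphism $E\to E\otimes\omega$.

Fix a generator $\gamma$ of $\widehat{\mathbb Z}(1)$. We use the geometric Sen operator of Rodríguez Camargo [RC22], which has the following properties.

- Every vector bundle $V$ on $X_{\text{prokét}}$ carries a functorial map $\Theta_V:V\to V\otimes\omega$.
- On a chart, $\Theta_V$ is $\log(\gamma)\,d\log T$ on the locally analytic vectors. In particular it is additive in tensor products.
- The functor $E\mapsto E\otimes\widehat{\mathcal O}$ identifies bundles on $X_{\text{két}}$ with the bundles $V$ for which $\Theta_V=0$.

**Corollary 6.4.** *A parabolic bundle $E$ with rational weights satisfies $E\otimes\widehat{\mathcal O}\simeq W\otimes\widehat{\mathcal O}$ for a representation $W$ of $\pi_1(U)$ if and only if it is semistable of degree zero. The functor $E\mapsto W$ is fully faithful.*

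*Proof.* The Sen operator vanishes on every subbundle of $E\otimes\widehat{\mathcal O}$, so these subbundles come from $E$. Apply Theorem 6.2. ∎

Fix a homomorphic section $\operatorname{Exp}:\mathfrak C\to1+\mathfrak m_{\mathfrak o}$ of the logarithm. Extend it to matrices and to finite $\mathfrak C$-algebras by using the exponential series on nilpotent parts.

**Theorem 6.5.** *Suppose $\deg\omega>0$. There is an exact equivalence between semistable parabolic Higgs bundles of degree zero and continuous $\mathfrak C$-representations of $\pi_1(U)$. The local monodromy at $P\in D$ is the finite order operator given by the weights, multiplied by $\operatorname{Exp}$ of the graded residue.*

*Proof.* We adapt the spectral twisting of [Fa05, He25, HX24]. Let $S$ be a spectral curve in the total space of $\omega$, defined by a monic polynomial and containing the zero section. Let $\mathcal A$ be its algebra over $X_{\mathfrak C}$, and let $\tau$ be the tautological section of $\mathcal A\otimes\omega$.

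A *twisting module* is an invertible $\mathcal A\otimes\widehat{\mathcal O}$-module $\mathcal K$ with Sen operator $\tau$, such that $\gamma$ acts on its fibre at each $P\in D$ by $\operatorname{Exp}(\operatorname{res}_P\tau)$.

*Existence.* Twisting modules exist locally. On a chart, let $\gamma$ act on a generator by a unit whose logarithm is $h=\tau/d\log T$. Near $P\in D$, take $\operatorname{Exp}(\lambda)\exp(h-\lambda)$ on the part of $S$ near an eigenvalue $\lambda$ of the residue. Elsewhere, pass to the étale cover given by $T^{1/p^n}$. This multiplies $h$ by $p^n$, and for large $n$ we can take $\exp(h)$.

By 6.3, two twisting modules differ by an invertible $\mathcal A$-module on the Kummer étale site. It has trivial local monodromy, so it comes from the étale site. Thus twisting modules form an $\mathcal A^\times$-gerbe. This gerbe is neutral, because $H^2(S^{\rm an},\mathbb G_m)=0$ for a curve over $\mathfrak C$ [Be93, §6.1].

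*Normalizing the degree.* Let $S'$ be a reduced irreducible component of $S$. By the residue theorem, the product of the local monodromies of the norm $N_{S'}(\mathcal K)$ is
$$\operatorname{Exp}\Bigl(\sum_P\operatorname{res}_P\operatorname{Tr}_{S'}\tau\Bigr)=1.$$
Let $\lambda$ be the degree of this norm. Its twist by a parabolic line bundle $\mathcal O(-\lambda P)$ comes from a character, by 5.2. The local monodromies of a character also have product $1$, so $\lambda\in\mathbb Z$.

After twisting $\mathcal K$ by a line bundle on $S$, all these norms therefore have degree zero. The isomorphism classes of twisting modules normalized in this way form a nonempty torsor under $\operatorname{Pic}^0(S)(\mathfrak C)$.

*Compatibility in $S$.* As $S$ varies, these torsors under algebraic groups form a filtered inverse system. Its limit is nonempty, by the compactness theorem [Bou, III, §7.4, Thm. 1] applied to the orbits of Zariski closed subgroups. These orbits satisfy the descending chain condition, and images and nonempty fibres of the transition maps are again such orbits.

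Choose an element of the limit, and rigidify the corresponding modules at a fixed point of the zero section over $U$. Since $\deg\omega>0$, we have $H^0(S,\mathcal O_S)=\mathfrak C$, so the rigidified modules have no nontrivial automorphisms. We obtain a compatible family $(\mathcal K_S)$.

*The equivalence.* Send a parabolic Higgs bundle $E$ supported on $S$ to $E\otimes_{\mathcal A}\mathcal K_S$. Conversely, by Cayley–Hamilton, $\Theta_V$ makes any bundle $V$ on $X_{\text{prokét}}$ into a module over some $\mathcal A$. Its twist by $\mathcal K_S^{-1}$ has zero Sen operator, so it comes from a parabolic Higgs bundle. These two functors are exact and quasi-inverse to each other.

They also preserve degrees. The determinant of a unit of $\mathcal A\otimes\widehat{\mathcal O}$ acting on $E$ is a product of powers of its norms along the components $S'$. Hence $\det(E\otimes_{\mathcal A}\mathcal K_S)\otimes\det E^{-1}$ is a product of powers of the $N_{S'}(\mathcal K_S)$, and has degree zero.

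So the functors preserve semistability, and Theorem 6.2 gives the equivalence. The formula for the local monodromy follows from the definition of $\mathcal K_S$. ∎

**Remark 6.6.** Suppose $D=\emptyset$. The equivalence of Faltings and Heuer, attached to a lifting of $X$ and an exponential, is exact and compatible with tensor products [He25]. It sends $(E,0)$ to $E\otimes\widehat{\mathcal O}$, and Higgs line bundles of degree zero to characters [Xu22]. It therefore preserves degrees and semistability. By Theorem 6.2, every semistable Higgs bundle of degree zero on $X_{\mathfrak C}$ comes from a representation under that equivalence, for every choice of the lifting and of the exponential.

## References

[An24] F. Andreatta, *On a $p$-adic version of Narasimhan and Seshadri's theorem*, arXiv:2406.12766.

[Ax70] J. Ax, *Zeros of polynomials over local fields—the Galois action*, J. Algebra 15 (1970).

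[Be93] V. Berkovich, *Étale cohomology for non-Archimedean analytic spaces*, Publ. Math. IHÉS 78 (1993).

[Bo07] N. Borne, *Fibrés paraboliques et champ des racines*, IMRN (2007).

[Bou] N. Bourbaki, *Théorie des ensembles*, Hermann (1970).

[BPR13] M. Baker, S. Payne, J. Rabinoff, *On the structure of non-Archimedean analytic curves*, Contemp. Math. 605 (2013).

[DLLZ23] H. Diao, K.-W. Lan, R. Liu, X. Zhu, *Logarithmic adic spaces: some foundational results*, Simons Symposia, Springer (2023).

[DW05] C. Deninger, A. Werner, *Vector bundles on $p$-adic curves and parallel transport*, Ann. Sci. ÉNS 38 (2005).

[DW20] C. Deninger, A. Werner, *Parallel transport for vector bundles on $p$-adic varieties*, J. Algebraic Geom. 29 (2020).

[Fa05] G. Faltings, *A $p$-adic Simpson correspondence*, Adv. Math. 198 (2005).

[He25] B. Heuer, *A $p$-adic Simpson correspondence for smooth proper rigid varieties*, Invent. Math. 240 (2025).

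[HX24] B. Heuer, D. Xu, *$p$-adic non-abelian Hodge theory for curves via moduli stacks*, arXiv:2402.01365.

[LS77] H. Lange, U. Stuhler, *Vektorbündel auf Kurven und Darstellungen der algebraischen Fundamentalgruppe*, Math. Z. 156 (1977).

[LSZ19] G. Lan, M. Sheng, K. Zuo, *Semistable Higgs bundles, periodic Higgs bundles and representations of algebraic fundamental groups*, J. Eur. Math. Soc. 21 (2019).

[Mi87] Y. Miyaoka, *The Chern classes and Kodaira dimension of a minimal variety*, Adv. Stud. Pure Math. 10 (1987).

[MS80] V. B. Mehta, C. S. Seshadri, *Moduli of vector bundles on curves with parabolic structures*, Math. Ann. 248 (1980).

[NS65] M. S. Narasimhan, C. S. Seshadri, *Stable and unitary vector bundles on a compact Riemann surface*, Ann. of Math. 82 (1965).

[RC22] J. E. Rodríguez Camargo, *Geometric Sen theory over rigid spaces*, arXiv:2205.02016.

[Sc12] P. Scholze, *Perfectoid spaces*, Publ. Math. IHÉS 116 (2012).

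[Sc17] P. Scholze, *Étale cohomology of diamonds*, arXiv:1709.07343.

[Si90] C. Simpson, *Harmonic bundles on noncompact curves*, J. Amer. Math. Soc. 3 (1990).

[Ta67] J. Tate, *$p$-divisible groups*, Proc. Conf. Local Fields, Springer (1967).

[Th05] A. Thuillier, *Théorie du potentiel sur les courbes en géométrie analytique non archimédienne*, thesis, Rennes (2005).

[UY86] K. Uhlenbeck, S.-T. Yau, *On the existence of Hermitian–Yang–Mills connections in stable vector bundles*, Comm. Pure Appl. Math. 39 (1986).

[Wi83] J.-P. Wintenberger, *Le corps des normes de certaines extensions infinies de corps locaux ; applications*, Ann. Sci. ÉNS 16 (1983).

[Wü23] M. Würthen, *Vector bundles with numerically flat reduction on rigid analytic varieties and $p$-adic local systems*, IMRN (2023).

[Xu17] D. Xu, *Transport parallèle et correspondance de Simpson $p$-adique*, Forum Math. Sigma 5 (2017).

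[Xu22] D. Xu, *Parallel transport for Higgs bundles over $p$-adic curves*, arXiv:2201.06697.

[XZ26] D. Xu, X. Zhu, *$p$-adic representations for rank-two nilpotent Higgs bundles*, arXiv:2611.39643.
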